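\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}{Question}[section]
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\nn}{\mathbb{N}}
\newcommand{\ee}{\varepsilon}
\newcommand{\eee}{\mathcal{E}}
\newcommand{\fff}{\mathcal{F}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\col}{\mathrm{col}}
\newcommand{\cemb}{\hookrightarrow_c}

\begin{document}

\title[Complemented subspaces of $L_p$]{The number and complexity of \\ the complemented subspaces of $L_p$}
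\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bourgain, Rosenthal, and Schechtman used an ordinal index to find $\aleph_1$ pairwise non-isomorphic complemented subspaces of $L_p$, $1<p<\infty$, $p\neq 2$. We prove that there is a continuum of such subspaces. More generally, every analytic quasi-order is realized by complemented embeddability between complemented subspaces of $L_p$, and isomorphism between these subspaces is a complete analytic equivalence relation. The examples are spanned by subsequences of one unconditional basic sequence, and for $p>2$ they all have the same Bourgain indices. We also obtain a continuum of closed ideals of operators on $L_p$, each generated by a single projection.
\end{abstract}

\thanks{2020 \textit{Mathematics Subject Classification}. Primary: 46B03, 46E30; Secondary: 03E15, 47L20.}
\thanks{\textit{Key words}: complemented subspaces, ordinal indices, operator ideals, analytic equivalence relations.}

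\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

To a Banach space $X$ and a basis $(e_i)$, Bourgain attached an ordinal which measures how close $X$ comes to containing $(e_i)$ \cite{Bo}. One of the best known applications of this idea concerns the complemented subspaces of $L_p=L_p[0,1]$, where $1<p<\infty$ and $p\neq 2$. The classical infinite dimensional examples are $\ell_p$, $\ell_2$, $\ell_p\oplus \ell_2$, $\ell_p(\ell_2)$, and $L_p$. Rosenthal found others, among them the space $X_p$ \cite{R}, and Schechtman obtained infinitely many by taking tensor powers of $X_p$ \cite{S}. Bourgain, Rosenthal, and Schechtman then constructed a family $(R^p_\alpha)_{\alpha<\omega_1}$ of complemented subspaces and used an ordinal $L_p$ index to show that it meets $\aleph_1$ isomorphism classes \cite{BRS}. These classes were identified by Alspach \cite{A}, and the construction has recently been studied in other function spaces \cite{KMS}.

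Ordinal indices are also a source of operator ideals. The spaces $R^p_\alpha$ give $\aleph_1$ closed ideals in the algebra $\mathfrak{L}(L_p)$, and Beanland, Causey, Freeman, and Wallis extended the Bourgain index to operators and derived transfinite chains of operator ideals from it \cite{BCFW}. On separable spaces, however, such an index has at most $\aleph_1$ values, and the classes it determines are linearly ordered. One would like to know how much structure is missed in this way. For closed ideals of $\mathfrak{L}(L_p)$, Schlumprecht and Zs\'ak found a continuum \cite{SZ}, and Johnson and Schechtman showed that the exact number is $2^{2^{\aleph_0}}$ \cite{JS}. These results do not yield new complemented subspaces. To the best of our knowledge, it has been open since \cite{BRS} whether one can prove, without the continuum hypothesis, that $L_p$ has a continuum of pairwise non-isomorphic complemented subspaces. Equivalently, the question is whether there is a continuum of separable $\mathcal{L}_p$ spaces. We refer to \cite{AO} and \cite{JS} for background.

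We answer this question affirmatively, and we show that the complemented subspaces of $L_p$ are as hard to classify as they could be. We construct an unconditional basic sequence $(f_n)$ in $L_p$ whose span is complemented. In Theorem \ref{main} we prove that for every analytic quasi-order $R$ on the Cantor set there is a continuous assignment $x\mapsto M_x\subset \nn$ for which the spaces $Y_x=[f_n:n\in M_x]$ satisfy
\[ Y_x \text{ is isomorphic to a complemented subspace of } Y_y \iff xRy, \]
and for which $Y_x$ is isomorphic to $Y_y$ exactly when $xRy$ and $yRx$. Taking $R$ to be equality gives a Cantor set of complemented subspaces, none of which is isomorphic to a complemented subspace of another. The general case shows that isomorphism between complemented subspaces of $L_p$ is a complete analytic equivalence relation. It therefore has the same complexity as isomorphism between arbitrary separable Banach spaces, which was determined by Ferenczi, Louveau, and Rosendal \cite{FLR}. In Section 6 we draw these conclusions, together with a corresponding one for the ideals generated by projections. We also show there that for $p>2$ the Bourgain indices, for all bases at once, fail to separate any two of the spaces $Y_x$.

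The spaces lie inside Schechtman's space $X_p\otimes X_p$. Its natural basis is a matrix of products of independent random variables, and a hypergraph selects a part of this matrix. The resulting norms, described in Section 3, are given by partitions and weights in the sense of Alspach and Tong \cite{AT}. The earlier work closest to ours is Alspach's theorem that $X_p\otimes X_p$ is not isomorphic to a complemented subspace of any $R^p_\alpha$ \cite{A}, which separates dependence of product type from dependence of tree type. We mix these two kinds of dependence according to a finite graph. In Section 4 we prove that a complemented embedding between two of our spaces induces a kind of random homomorphism between their hypergraphs. In Section 5 we recover from it homomorphisms between large parts of the finite graphs, and we rule these out with Erd\H{o}s' graphs of large girth and small independence number \cite{E}.

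Several of the tools are borrowed. Erd\H{o}s' graphs are the classical source of antichains in the homomorphism order \cite{HN}. Studying a complemented embedding through products of matrix entries is standard in work on uniqueness of unconditional bases, for example \cite{CK}. The coding of a quasi-order by trees is due to Louveau and Rosendal \cite{LR}, and we use it as in \cite{FLR}. There the branches are labeled by spaces $\ell_q$ with varying $q$, which are not available among the complemented subspaces of $L_p$.

\section{Trees, graphs, and combinatorial lemmas}

\subsection{Notation, trees, and analytic quasi-orders}

Scalars may be real or complex. We write $\nn=\{1,2,\ldots\}$ and $\nn_0=\nn\cup\{0\}$, square brackets denote closed linear spans, and $X\cong Y$ means that $X$ and $Y$ are isomorphic. We say that $X$ \emph{embeds $C$-complementably} in $Y$ if there are operators $A:X\to Y$ and $B:Y\to X$ with $BA=I_X$, $\|A\|\leqslant 1$, and $\|B\|\leqslant C$. We write $X\cemb Y$ if this holds for some $C$, that is, if $X$ is isomorphic to a complemented subspace of $Y$. The phrase \emph{almost all} always means all but finitely many. All measures on countable sets are non-negative.

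We need the Cantor--Bernstein principle for unconditional bases (see \cite{W}).

\begin{lemma}\label{CB}
If $X$ and $Y$ have unconditional bases, each of which is equivalent to a subfamily of the other, then $X\cong Y$.
\end{lemma}

\begin{proof}
Let $f:I\to J$ and $g:J\to I$ be the injections between the index sets which give the equivalences. The usual proof of the Cantor--Bernstein theorem gives partitions $I=I_1\cup I_2$ and $J=J_1\cup J_2$ with $f(I_1)=J_1$ and $g(J_2)=I_2$. These split $X$ and $Y$ into direct sums with isomorphic summands.
\end{proof}

For a sequence $s$, we let $|s|$ be its length and $s|_k$ its initial segment of length $k$, and $s\preceq s'$ means that $s$ is an initial segment of $s'$. Sums and inequalities of sequences of equal length are taken coordinatewise. A \emph{tree on} $2\times 2\times \nn_0$ is a set of triples $(u,u',s)\in 2^{<\nn}\times 2^{<\nn}\times \nn_0^{<\nn}$ of sequences of equal length which is closed under passing to initial segments. A \emph{quasi-order} is a reflexive and transitive relation.

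\begin{theorem}[{\cite[Theorem 2.4]{LR}}]\label{normal form}
For every analytic quasi-order $R$ on $2^\nn$ there is a tree $S$ on $2\times 2\times \nn_0$ such that:
\begin{enumerate}[(i)]
\item $xRy$ if and only if there is $\beta\in \nn_0^\nn$ with $(x|_k,y|_k,\beta|_k)\in S$ for all $k$;
\item if $(u,u',s)\in S$ and $s\leqslant s'$, then $(u,u',s')\in S$;
\item $(u,u,s)\in S$ whenever $|u|=|s|$;
\item if $(u,u',s)\in S$ and $(u',u'',s')\in S$, then $(u,u'',s+s')\in S$.
\end{enumerate}
\end{theorem}

When $R$ is equality, one may take $S=\{(u,u,s):|u|=|s|\}$. Thus no descriptive set theory is needed to obtain a continuum of spaces.

\subsection{Convex means}

A family $\fff$ of finite subsets of a countable set $\Lambda$ is \emph{precompact} if its closure in $2^\Lambda$ contains only finite sets. The following is a form of Pt\'ak's lemma \cite{P}.

\begin{lemma}\label{ptak}
Let $\fff$ be a precompact family of subsets of $\Lambda$, let $L\subset \nn$ be infinite, and let $(I_m)_{m\in L}$ be pairwise disjoint finite subsets of $\Lambda$. For every $\ee>0$ there is a finitely supported probability measure $\lambda$ on $L$ such that
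\[ \lambda(\{m: F\cap I_m\neq \varnothing\})\leqslant \ee \qquad\text{for all } F\in \fff. \]
\end{lemma}

\begin{proof}
Let $g_m$ be the indicator function of $\{F: F\cap I_m\neq \varnothing\}$ on the compact space $\overline{\fff}$. The functions $g_m$ are continuous, uniformly bounded, and pointwise null. Hence they are weakly null in $C(\overline{\fff})$, and by Mazur's theorem some convex combination of them has norm at most $\ee$.
\end{proof}

\subsection{Graphs of large girth}

A \emph{homomorphism} between graphs is a map of the vertices which sends adjacent vertices to adjacent vertices. Erd\H{o}s \cite{E} proved that for every $g\in \nn$ and $\ee>0$ there are arbitrarily large finite graphs which have no cycle of length at most $g$, and in which no independent set contains more than a proportion $\ee$ of the vertices. Using this, we fix integers $2=n_0<n_1<\ldots$ and, for $i\in \nn$, a graph $G_i$ on $\{1,\ldots,n_i\}$ such that $G_i$ has no cycle of length at most $n_{i-1}$ and every independent set in $G_i$ has at most $n_i/(i^2n_{i-1})$ elements.

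\begin{lemma}\label{graphs}
Suppose that $i\neq j$ and that the subgraph of $G_i$ induced on a set $T$ admits a homomorphism into $G_j$. Then $|T|\leqslant n_i/i^2$.
\end{lemma}

\begin{proof}
The image of $T$ induces a subgraph of $G_j$ which can be properly colored with $n_{i-1}$ colors. If $j<i$, this is because $n_j\leqslant n_{i-1}$. If $j>i$, the subgraph has at most $n_i\leqslant n_{j-1}$ vertices, so it is a forest and two colors suffice. Pulling back the coloring divides $T$ into at most $n_{i-1}$ independent sets.
\end{proof}

\section{The space of a hypergraph}

Until the proof of Theorem \ref{main}, we fix $2<p<\infty$ and put
\[ \gamma=\frac12-\frac1p. \]
By a \emph{hypergraph} we mean a triple $H=(V,\eee,\pi)$, where $V$ is a countable set of \emph{vertices}, $\eee$ is a family of non-empty finite subsets of $V$, called \emph{edges}, which covers $V$, and $\pi$ assigns a \emph{weight} in $(0,1]$ to each vertex and each edge. A \emph{row} is a pair $r=(E,j)\in \eee\times \nn$. For such a row we let $\pi_r=\pi_E$, and we write $v\in r$ if $v\in E$. In particular, every vertex belongs to infinitely many rows. Let
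\[ \Omega=\{(v,r): r\text{ is a row and } v\in r\}. \]
We identify a row $r$ with the finite set of points of $\Omega$ having second coordinate $r$. The \emph{column} of a vertex $v$ is the set of points of $\Omega$ having first coordinate $v$. For $z\in c_{00}(\Omega)$, define
\begin{align*}
\|z\|_{\pt}&=\Bigl(\sum_{v,r}\pi_v\pi_r|z(v,r)|^p\Bigr)^{1/p}, &
\|z\|_{\row}&=\Bigl(\sum_r\pi_r\Bigl(\sum_v\pi_v|z(v,r)|^2\Bigr)^{p/2}\Bigr)^{1/p},\\
\|z\|_2&=\Bigl(\sum_{v,r}\pi_v\pi_r|z(v,r)|^2\Bigr)^{1/2}, &
\|z\|_{\col}&=\Bigl(\sum_v\pi_v\Bigl(\sum_r\pi_r|z(v,r)|^2\Bigr)^{p/2}\Bigr)^{1/p}.
\end{align*}
Let $\|z\|$ be the maximum of these four numbers, and let $Z(H)$ be the completion of $c_{00}(\Omega)$ under this norm. The unit vectors $(e_a)_{a\in \Omega}$ form a $1$-unconditional basis of $Z(H)$. For $\Delta\subset \Omega$, we let $\Delta z$ denote the restriction of $z$ to $\Delta$.

We will use the following facts without comment. On sums of disjointly supported vectors, $\|\cdot\|_{\pt}^p$ and $\|\cdot\|_2^2$ are additive, and $\|\cdot\|_{\col}^2$ is subadditive by the triangle inequality in $\ell_{p/2}$. If no row meets the supports of two of the summands, then $\|\cdot\|_{\row}^p$ is additive. If no column does, then $\|\cdot\|_{\col}^p$ is additive.

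An \emph{embedding} of $H$ into $H'$ is an injection of the vertices which carries edges onto edges and preserves all weights. It identifies the basis of $Z(H)$ isometrically with a subfamily of the basis of $Z(H')$.

Let $(\xi_v)$ and $(\eta_r)$ be two families, each consisting of independent, symmetric, $\{-1,0,1\}$-valued random variables on $[0,1]$, with $\Ex|\xi_v|=\pi_v$ and $\Ex|\eta_r|=\pi_r$. Define $f_{v,r}=\xi_v\otimes \eta_r$ on $[0,1]^2$. These functions are orthogonal. The next result is essentially in \cite{S}, and we include the proof for convenience.

\begin{proposition}\label{complemented}
The family $(f_a)_{a\in \Omega}$ in $L_p([0,1]^2)$ is equivalent to the basis of $Z(H)$. For every $M\subset \Omega$, the orthogonal projection onto $[f_a:a\in M]$ is bounded on $L_p([0,1]^2)$. The constants depend only on $p$.
\end{proposition}

\begin{proof}
We write $\approx$ for equivalence up to constants depending only on $p$. By Rosenthal's theorems \cite[Theorems 3 and 4]{R},
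\begin{equation}\label{rosenthal}
\Ex\Bigl|\sum_r c_r\eta_r\Bigr|^p\approx \sum_r\pi_r|c_r|^p+\Bigl(\sum_r\pi_r|c_r|^2\Bigr)^{p/2},
\end{equation}
and the orthogonal projection onto $[\eta_r]$ is bounded on $L_p$ by a constant depending only on $p$. The same is true of $(\xi_v)$. Formula \eqref{rosenthal} remains valid for coefficients in a Hilbert space. Indeed, by symmetry and the Khintchine--Kahane inequality, its left side is equivalent to $\Ex(\sum_r|c_r|^2\eta_r^2)^{p/2}$, which depends only on the norms of the coefficients.

Let $z$ be a finitely supported function on the set of all pairs $(v,r)$, whether or not $v\in r$, and put $g_v=\sum_r z(v,r)\eta_r$. Integrating first in the variable of the $\xi_v$, we get
\[ \Bigl\|\sum_{v,r}z(v,r)f_{v,r}\Bigr\|_{L_p}^p\approx \sum_v\pi_v\Ex|g_v|^p+\Ex\Bigl(\sum_v\pi_v|g_v|^2\Bigr)^{p/2}. \]
By \eqref{rosenthal}, the first term is equivalent to $\|z\|_{\pt}^p+\|z\|_{\col}^p$. By its Hilbert space version, the second is equivalent to $\|z\|_{\row}^p+\|z\|_2^p$. This proves the first assertion and shows that the full matrix $(f_{v,r})$ is unconditional. The orthogonal projection onto the span of the full matrix is the tensor product of the two projections above, so it is bounded on $L_p([0,1]^2)$ by Fubini's theorem. Composing it with a coordinate projection gives the second assertion.
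\end{proof}

\section{Complemented embeddings}

In this section we show that a complemented embedding of $Z(H)$ into $Z(H')$ acts like a random map of the vertices which sends a definite part of each edge into an edge. The important point is that the distribution $P_v$ of the image of $v$ does not depend on the edge in which $v$ is considered.

\begin{theorem}\label{rigidity}
Let $H=(V,\eee,\pi)$ and $H'=(V',\eee',\pi')$ be hypergraphs. Suppose that all weights of $H$ are equal to $\theta$, that $Z(H)$ embeds $C$-complementably in $Z(H')$, and that $80C\theta^\gamma\leqslant 1$. Then there are $\delta>0$, a cofinite set $V_0\subset V$, and finitely supported measures $(P_v)_{v\in V_0}$ on $V'$, each of mass at most $1$, with the following properties.
\begin{enumerate}[(i)]
\item Each $v'\in V'$ lies in the support of only finitely many $P_v$.
\item Let $E\subset V_0$ be an edge of $H$, let $w$ be a probability measure on $E$, and let $(\Gamma_v)_{v\in E}$ be pairwise disjoint subsets of $V'$ with $\sum_{v\in E}w_vP_v(V'\setminus \Gamma_v)\leqslant \delta$. Then
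\[ \sup_{E'\in \eee'} w\bigl(\{v\in E:\Gamma_v\cap E'\neq \varnothing\}\bigr)\geqslant (2C)^{-1/\gamma}\,\theta. \]
\end{enumerate}
\end{theorem}

For the rest of the section we assume the hypotheses of the theorem. Fix $A:Z(H)\to Z(H')$ and $B:Z(H')\to Z(H)$ with $BA=I$, $\|A\|\leqslant 1$, and $\|B\|\leqslant C$. Let $\Omega$ and $\Omega'$ be the index sets of the two bases. For $a\in \Omega$, put $z_a=Ae_a$, so that
\[ \|z_a\|\leqslant \|e_a\|=\theta^{2/p}. \]
Define a measure $\mu_a$ on $\Omega'$ by
\[ \mu_a(\{b\})=|z_a(b)|\,|(Be_b)(a)|. \]
Since $\sum_b z_a(b)(Be_b)(a)=1$, we have $\mu_a(\Omega')\geqslant 1$. In the expressions $\Gamma z$ and $\mu_a(\Gamma)$, a set $\Gamma\subset V'$ stands for the union of its columns. In this way $\mu_a$ also defines a measure on $V'$.

The first lemma is the usual diagonal argument (see \cite{T}).

\begin{lemma}\label{diagonal}
If $F\subset \Omega$ is finite, $(\Delta_a)_{a\in F}$ are pairwise disjoint subsets of $\Omega'$, and $(c_a)_{a\in F}$ are scalars, then
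\[ \Bigl\|\sum_{a\in F}c_a\mu_a(\Delta_a)e_a\Bigr\|\leqslant C\Bigl\|\sum_{a\in F}c_a\Delta_az_a\Bigr\|. \]
In particular, $\mu_a(\Omega')\leqslant C$ for every $a\in \Omega$.
\end{lemma}

\begin{proof}
Multiply the coordinates of $\Delta_az_a$ by unimodular scalars to obtain a vector $\tilde z_a$ with $(B\tilde z_a)(a)=\mu_a(\Delta_a)$. For signs $\ee=(\ee_a)_{a\in F}$, let $D_\ee$ be the contraction $z\mapsto \sum_{a\in F}\ee_az(a)e_a$ on $Z(H)$. The vector on the left is the average over $\ee$ of $D_\ee B(\sum_a\ee_ac_a\tilde z_a)$. By disjointness, $\|\sum_a\ee_ac_a\tilde z_a\|=\|\sum_ac_a\Delta_az_a\|$ for every $\ee$.
\end{proof}

Call a seminorm $q$ on $Z(H')$ \emph{Euclidean} if $q\leqslant \|\cdot\|$ and $q(z)^2=\sum_b g(b)|z(b)|^2$ for some $g\geqslant 0$.

\begin{lemma}\label{euclidean}
Let $q$ be a Euclidean seminorm. Then almost all $v\in V$ have the property that $q(z_{v,r})\leqslant 2\theta$ for almost all rows $r\ni v$.
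\end{lemma}

\begin{proof}
Suppose not, and fix an integer $m\geqslant 1/\theta$. We can choose a set $F\subset \Omega$ of $m^2$ points, lying in distinct rows, with $m$ points in each of $m$ columns, such that $q(z_a)>2\theta$ for all $a\in F$. For any signs, the vector $z=\sum_{a\in F}\pm e_a$ satisfies
\[ \|z\|_{\row}\leqslant \|z\|_{\pt}=(m\theta)^{2/p},\qquad \|z\|_{\col}=(m\theta)^{1/p+1/2},\qquad \|z\|_2=m\theta. \]
Thus $\|z\|=m\theta$. Averaging $q(Az)^2$ over the signs gives $4\theta^2m^2<\sum_{a\in F}q(z_a)^2\leqslant m^2\theta^2$, a contradiction.
\end{proof}

Let $V_0$ be the set of those $v\in V$ for which $\|z_{v,r}\|_2\leqslant 2\theta$ for almost all $r\ni v$. It is cofinite by Lemma \ref{euclidean}. For $v\in V_0$, a \emph{separated list for} $v$ is a finite sequence of pairs $(r_i,\Delta_i)$, where the $r_i$ are distinct rows containing $v$, the $\Delta_i\subset \Omega'$ are pairwise disjoint finite unions of rows of $H'$, and
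\[ \|z_{v,r_i}\|_2\leqslant 2\theta,\qquad \mu_{v,r_i}(\Omega'\setminus \Delta_i)\leqslant 1/20. \]
Any separated list for $v$, including the empty one, can be extended by a pair $(r,\Delta)$ for almost all $r\ni v$. Indeed, $(e_{v,r})_{r\ni v}$ is equivalent to the $\ell_2$ basis, so $(z_{v,r})_{r\ni v}$ is weakly null. For each fixed $b\in\Omega'$ the numbers $(Be_b)(v,r)$ are bounded, and hence $\mu_{v,r}(\{b\})\to 0$. Therefore the finite set $\bigcup_i\Delta_i$ has $\mu_{v,r}$-measure less than $1/20$ for almost all $r\ni v$, and for such $r$ a large enough finite union of the remaining rows serves as $\Delta$.

Put $d=\lceil \theta^{-2}\rceil$.

\begin{lemma}\label{column}
Let $(r_i,\Delta_i)_{i=1}^d$ be a separated list for $v\in V_0$, and let $\Gamma_1,\ldots,\Gamma_d\subset V'$. Suppose either that the sets $\Gamma_i$ are pairwise disjoint, or that $\|\Gamma_iz_{v,r_i}\|_{\col}\leqslant 4\theta$ for each $i$. Then
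\[ \sum_{i=1}^d\mu_{v,r_i}(\Gamma_i)\leqslant d/10. \]
\end{lemma}

\begin{proof}
Let $\Delta_i'$ be the part of $\Delta_i$ which lies in the columns of $\Gamma_i$, and let $z=\sum_i\Delta_i'z_{v,r_i}$. No row meets the supports of two summands. Since $d\theta^2\geqslant 1$, both $\|z\|_{\pt}$ and $\|z\|_{\row}$ are at most $(d\theta^2)^{1/p}\leqslant \theta\sqrt d$. Also $\|z\|_2\leqslant 2\theta\sqrt d$. Under the first hypothesis $\|z\|_{\col}\leqslant (d\theta^2)^{1/p}$, and under the second $\|z\|_{\col}\leqslant 4\theta\sqrt d$. In both cases $\|z\|\leqslant 4\theta\sqrt d$. By the Cauchy--Schwarz inequality and Lemma \ref{diagonal},
\[ \frac{\theta^{1/p+1/2}}{\sqrt d}\sum_{i=1}^d\mu_{v,r_i}(\Delta_i')\leqslant \Bigl\|\sum_{i=1}^d\mu_{v,r_i}(\Delta_i')e_{v,r_i}\Bigr\|_{\col}\leqslant 4C\theta\sqrt d. \]
Thus $\sum_i\mu_{v,r_i}(\Delta_i')\leqslant 4C\theta^\gamma d\leqslant d/20$. Finally, $\mu_{v,r_i}(\Gamma_i)\leqslant \mu_{v,r_i}(\Delta_i')+1/20$.
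\end{proof}

\begin{lemma}\label{domination}
\begin{enumerate}[(i)]
\item Let $\Gamma\subset V'$ be finite. Then almost all $v\in V_0$ have the property that $\mu_{v,r}(\Gamma)\leqslant 1/10$ for almost all $r\ni v$.
\item For every $v\in V_0$ there is a measure $\sigma_v$ on $V'$, of mass at most $Cd$, such that almost all $r\ni v$ satisfy
\[ \mu_{v,r}(\Gamma)\leqslant \sigma_v(\Gamma)+1/10\qquad\text{for every }\Gamma\subset V'. \]
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ The number $\|\Gamma z\|_{\col}^2$ is the norm of the non-negative vector $\bigl(\sum_{r'}\pi'_{r'}|z(v',r')|^2\bigr)_{v'\in \Gamma}$ in a finite dimensional weighted $\ell_{p/2}$ space. Choose finitely many non-negative functionals in the dual ball of this space which norm its non-negative vectors to within a factor of $4$. They give Euclidean seminorms $q_1,\ldots,q_l$ with $\|\Gamma z\|_{\col}\leqslant 2\max_jq_j(z)$ for all $z\in Z(H')$. By Lemma \ref{euclidean}, almost all $v\in V_0$ satisfy $\|\Gamma z_{v,r}\|_{\col}\leqslant 4\theta$ for almost all $r\ni v$. Fix such a $v$. If $\mu_{v,r}(\Gamma)>1/10$ for infinitely many $r\ni v$, we can build a separated list of length $d$ from rows satisfying both inequalities. This contradicts Lemma \ref{column} with $\Gamma_1=\ldots=\Gamma_d=\Gamma$.

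$(ii)$ We build a separated list for $v$ one term at a time. Suppose that $i<d$ terms have been chosen. Let $\sigma^i$ be the pointwise maximum of the measures which $\mu_{v,r_1},\ldots,\mu_{v,r_i}$ define on $V'$, with $\sigma^0=0$. Its mass is at most $Cd$. If $\sigma^i$ has the required property, we stop. Otherwise, there are infinitely many $r\ni v$ for which $\mu_{v,r}(\Gamma)>\sigma^i(\Gamma)+1/10$ for some $\Gamma$, and we extend the list by one of them. Then $\sigma^{i+1}(V')>\sigma^i(V')+1/10$.

Suppose that the list reaches length $d$. Partition $V'$ into sets $\Gamma_1,\ldots,\Gamma_d$ such that $\sigma^d$ agrees with $\mu_{v,r_i}$ on $\Gamma_i$. Then $\sum_i\mu_{v,r_i}(\Gamma_i)=\sigma^d(V')>d/10$, contrary to Lemma \ref{column}. Hence the process stops earlier.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
Choose finite sets $\varnothing=O_0\subset O_1\subset \ldots$ with union $V'$. By Lemma \ref{domination}$(i)$, we can choose integers $l(v)\geqslant 0$, $v\in V_0$, each value being taken only finitely many times, such that for each $v\in V_0$,
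\[ \mu_{v,r}(O_{l(v)})\leqslant 1/10\qquad\text{for almost all } r\ni v. \]
Let $\sigma_v$ be given by Lemma \ref{domination}$(ii)$. Choose a finite set $K_v\subset V'\setminus O_{l(v)}$ with $\sigma_v\bigl(V'\setminus (O_{l(v)}\cup K_v)\bigr)\leqslant 1/10$. Let $P_v$ be the restriction of $\sigma_v/(Cd)$ to $K_v$, and put $\delta=1/(5Cd)$. Property $(i)$ is clear. Moreover, for each $v\in V_0$, almost all $r\ni v$ satisfy
\begin{equation}\label{lower}
\mu_{v,r}(\Gamma)\geqslant 1-\mu_{v,r}(V'\setminus \Gamma)\geqslant \frac{7}{10}-Cd\,P_v(V'\setminus \Gamma)\qquad\text{for every }\Gamma\subset V'.
\end{equation}

Let $E$, $w$, and $(\Gamma_v)$ be as in $(ii)$, and let $\kappa$ be the supremum to be estimated. Since $E$ is finite, we can choose a row $r=(E,j)$ such that \eqref{lower} and $\|z_{v,r}\|_2\leqslant 2\theta$ hold for every $v\in E$. Then $\sum_vw_v\mu_{v,r}(\Gamma_v)\geqslant 1/2$, and so
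\begin{equation}\label{rowlower}
\Bigl\|\sum_{v\in E}w_v^{1/2}\mu_{v,r}(\Gamma_v)e_{v,r}\Bigr\|_{\row}=\theta^{1/p+1/2}\Bigl(\sum_{v\in E}w_v\mu_{v,r}(\Gamma_v)^2\Bigr)^{1/2}\geqslant \frac12\theta^{1/p+1/2}.
\end{equation}

Put $y_v=\Gamma_vz_{v,r}$ and $y=\sum_vw_v^{1/2}y_v$. No column meets the supports of two of the $y_v$, and $\|y_v\|^p\leqslant \theta^2$. If $y_v\neq 0$, then $\Gamma_v$ meets an edge, so $w_v\leqslant \kappa$. It follows that
\[ \|y\|_{\pt}^p,\ \|y\|_{\col}^p\leqslant \kappa^{p/2-1}\theta^2,\qquad \|y\|_2\leqslant 2\theta. \]
For a row $r'=(E',j')$ of $H'$, let $s_v(r')=\sum_{v'}\pi'_{v'}|y_v(v',r')|^2$. This vanishes unless $\Gamma_v\cap E'\neq \varnothing$, so H\"older's inequality gives
\[ \Bigl(\sum_vw_vs_v(r')\Bigr)^{p/2}\leqslant \kappa^{p/2-1}\sum_vw_vs_v(r')^{p/2}. \]
Multiplying by $\pi'_{r'}$ and summing over $r'$, we obtain $\|y\|_{\row}^p\leqslant \kappa^{p/2-1}\theta^2$ as well. Hence $\|y\|\leqslant \max\{\kappa^\gamma\theta^{2/p},2\theta\}$. By Lemma \ref{diagonal} and \eqref{rowlower},
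\[ \frac12\leqslant C\max\bigl\{(\kappa/\theta)^\gamma,\,2\theta^\gamma\bigr\}. \]
Since $2C\theta^\gamma<1/2$, we conclude that $\kappa\geqslant (2C)^{-1/\gamma}\theta$.
\end{proof}

\section{Distinction between spaces}

This section is devoted to our main result. We give the subsets of $\nn$ the topology of $2^\nn$.

\begin{theorem}\label{main}
There is an orthogonal sequence $(f_n)$ of $\{-1,0,1\}$-valued functions on $[0,1]$ with the following properties.
\begin{enumerate}[(i)]
\item For each $1<p<\infty$, the orthogonal projections onto the spaces $[f_n:n\in M]$, $M\subset \nn$, are uniformly bounded on $L_p$.
\item For every analytic quasi-order $R$ on $2^\nn$ there is a continuous map $x\mapsto M_x\subset \nn$ such that, for each $1<p<\infty$ with $p\neq 2$, the subspaces $Y_x=[f_n:n\in M_x]$ of $L_p$ satisfy:
\begin{enumerate}[(a)]
\item $Y_x\cemb Y_y$ if and only if $xRy$;
\item $Y_x\cong Y_y$ if and only if $xRy$ and $yRx$;
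\item $Y_x\cong Y_x\oplus Y_x$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\subsection{The hypergraphs}

Fix a bijection $\iota:2^{<\nn}\setminus\{\varnothing\}\to \nn$ with $\iota(u)\geqslant |u|$ for all $u$. A \emph{site} is a triple $\nu=(N,u,s)$, where $N\in \nn$, and $u\in 2^{<\nn}$ and $s\in \nn_0^{<\nn}$ are non-empty sequences of the same length. We call $N$ the \emph{width} and $u$ the \emph{label} of $\nu$. We write $(N,u,s)\preceq (N',u',s')$ if $N=N'$, $u\preceq u'$, and $s\preceq s'$. To the site $\nu$ we attach the graph $G_\nu=G_{\iota(u)}$, which has $n(\nu)=n_{\iota(u)}$ vertices.

A \emph{letter} is a triple $(\nu,t,m)$, where $\nu$ is a site, $1\leqslant t\leqslant n(\nu)$, and $m\in \nn$. For a site $\nu$, natural numbers $\mm=(m_1<\ldots<m_{n(\nu)})$, and $1\leqslant t\leqslant n(\nu)$, let
\[ v_t(\nu,\mm)=\{(\nu,t,m_t)\}\cup\{(\nu,\tau,m_\tau):\tau<t\text{ and }\tau\text{ is not adjacent to }t\text{ in }G_\nu\}. \]
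These finite sets of letters will be our vertices. Thus $v=v_t(\nu,\mm)$ remembers the first $t$ entries of $\mm$, except for those at the neighbors of $t$. We say that $v$ has site $\nu$, \emph{position} $t$, and \emph{head} $h(v)=(\nu,t,m_t)$. All three are determined by the set $v$. A \emph{block at} $\nu$ is a set of vertices of the form $\{v_t(\nu,\mm):1\leqslant t\leqslant n(\nu)\}$. We record three properties.
\begin{enumerate}[(V1)]
\item Each letter is the head of only finitely many vertices, because $\mm$ is increasing.
\item The family of all vertices is precompact, because a vertex which contains a letter $(\nu,t,m)$ has at most $n(\nu)$ elements.
\item If $v$ and $v'$ belong to the same block at $\nu$, and $h(v)\notin v'$ and $h(v')\notin v$, then the positions of $v$ and $v'$ are adjacent in $G_\nu$.
\end{enumerate}
An \emph{edge of width} $N$ is a union $b_1\cup\ldots\cup b_l$, where $1\leqslant l\leqslant N$, the set $b_i$ is a block at $\nu_i$, and $\nu_1\prec\ldots\prec\nu_l$ are distinct sites of width $N$. We give the weight $N^{-1/2}$ to each edge of width $N$ and to each vertex whose site has width $N$. This defines a hypergraph $\hh$. For a set $\Sigma$ of sites, let $\hh(\Sigma)$ consist of the vertices and edges of $\hh$ which involve only sites from $\Sigma$.

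Now fix an analytic quasi-order $R$ on $2^\nn$ and a tree $S$ as in Theorem \ref{normal form}. For $x\in 2^\nn$, let
\[ \Sigma_x=\{(N,u,s)\text{ a site}:(u,x|_{|u|},s)\in S\},\qquad H_x=\hh(\Sigma_x). \]

\begin{proposition}\label{easy}
If $xRy$, then $H_x$ embeds into $H_y$. Moreover, $Z(H_x)\cong Z(H_x)\oplus Z(H_x)$ for every $x$.
\end{proposition}

\begin{proof}
An injection $\Sigma_x\to \Sigma_y$ which preserves widths, labels, and the order $\preceq$ induces an embedding of $H_x$ into $H_y$, obtained by applying it to the first coordinate of each letter. If $\beta$ witnesses $xRy$ as in Theorem \ref{normal form}$(i)$, then $(N,u,s)\mapsto (N,u,s+\beta|_{|s|})$ is such an injection, by Theorem \ref{normal form}$(iv)$.

By Theorem \ref{normal form}$(ii)$, replacing the first entry $s_1$ of $s$ by $2s_1$, or by $2s_1+1$, gives two such injections of $\Sigma_x$ into itself. Their ranges are disjoint. Hence the natural basis of $Z(H_x)\oplus Z(H_x)$ is equivalent to a subfamily of the basis of $Z(H_x)$, and Lemma \ref{CB} applies.
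\end{proof}

\subsection{Recovering the labels}

The next lemma is where we use that a vertex forgets the entries at its neighbors. The measure attached to the vertex cannot depend on those entries, so neither can most of the vertices in its support.

\begin{lemma}\label{block}
Let $H=\hh(\Sigma)$ and $H'=\hh(\Sigma')$ have vertex sets $V$ and $V'$. Let $V_0\subset V$ be cofinite, and let $(P_v)_{v\in V_0}$ be finitely supported measures on $V'$, of mass at most $1$, which satisfy Theorem \ref{rigidity}$(i)$. Fix $\nu\in \Sigma$, a finite set $O\subset V'$, and $\ee>0$, and put $n=n(\nu)$. Then there are a block $\{v_1,\ldots,v_n\}\subset V_0$ at $\nu$ and pairwise disjoint finite sets $\Gamma_1,\ldots,\Gamma_n\subset V'\setminus O$ such that:
\begin{enumerate}[(i)]
\item $P_{v_t}(V'\setminus \Gamma_t)\leqslant \ee$ for each $t$;
\item if $b'$ is a block at $\nu'\in \Sigma'$, then the subgraph of $G_\nu$ induced on $\{t:\Gamma_t\cap b'\neq \varnothing\}$ admits a homomorphism into $G_{\nu'}$.
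\end{enumerate}
\end{lemma}

\begin{proof}
We recursively choose probability measures $\lambda_1,\ldots,\lambda_n$ on $\nn$ with successive finite supports $L_1<\ldots<L_n$. Suppose that $\lambda_\tau$ has been chosen for $\tau<t$. For $m$ larger than all members of the earlier supports, let $V(t,m)$ be the set of all vertices $v_t(\nu,\mm)$ with $m_\tau\in L_\tau$ for $\tau<t$ and $m_t=m$. These sets are finite and are pairwise disjoint as $m$ varies, so they are contained in $V_0$ for large $m$. For such $m$, put
\[ V'(t,m)=\bigcup_{v\in V(t,m)}\supp(P_v),\qquad I(t,m)=\{h(v'):v'\in V'(t,m)\}. \]
By (V1) and Theorem \ref{rigidity}$(i)$, each letter belongs to $I(t,m)$ for only finitely many $m$. We can therefore find an infinite set $L$ of such integers $m$ for which the finite sets $I(t,m)$, $m\in L$, are pairwise disjoint and
\begin{equation}\label{new}
v'\cap I(t,m)=\varnothing\quad\text{whenever } m\in L \text{ and } v'\in O\cup\bigcup_{\tau<t}\ \bigcup_{m'\in L_\tau}V'(\tau,m').
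\end{equation}
Let $D(t,m)=\{v'\in V':v'\cap I(t,m)\neq \varnothing\}$. By (V2) and Lemma \ref{ptak}, there is a finitely supported probability measure $\lambda_t$ on $L$ such that
\begin{equation}\label{rare}
\lambda_t(\{m:v'\in D(t,m)\})\leqslant \ee/n^2\qquad\text{for every } v'\in V'.
\end{equation}
This completes the recursion.

Choose $\mm$ at random according to $\lambda_1\times\ldots\times\lambda_n$, and write $v_t=v_t(\nu,\mm)$. If $\tau<t$ are adjacent in $G_\nu$, then $v_t$ does not depend on $m_\tau$. Integrating first in $m_\tau$ and using \eqref{rare}, we see that the expectation of $P_{v_t}(D(\tau,m_\tau))$ is at most $\ee/n^2$. Hence we may fix $\mm\in \prod_t L_t$ for which the sum of these quantities, over all adjacent pairs $\tau<t$, is at most $\ee$. Define
\[ \Gamma_t=\supp(P_{v_t})\setminus \bigcup\{D(\tau,m_\tau):\tau<t,\ \tau\text{ is adjacent to }t\}. \]
Then $(i)$ holds.

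If $v''\in \Gamma_t$, then $h(v'')\in I(t,m_t)$. By \eqref{new}, $h(v'')\notin v'$ whenever $v'\in O$, or $v'\in \Gamma_\tau$ with $\tau<t$. Since $h(v'')\in v''$, the sets $\Gamma_t$ are disjoint from $O$ and from each other. Suppose now that $\tau<t$ are adjacent, $v'\in \Gamma_\tau$, and $v''\in \Gamma_t$. Then $h(v')\in I(\tau,m_\tau)$ and $v''\notin D(\tau,m_\tau)$, so we also have $h(v')\notin v''$. If $v'$ and $v''$ lie in a common block at $\nu'$, then (V3) shows that their positions are adjacent in $G_{\nu'}$. Thus we obtain the homomorphism in $(ii)$ by sending $t$ to the position of any member of $\Gamma_t\cap b'$.
\end{proof}

\subsection{Recovering a branch}

\begin{proposition}\label{hard}
If $Z(H_x)\cemb Z(H_y)$, then $xRy$.
\end{proposition}

\begin{proof}
Suppose that $Z(H_x)$ embeds $C$-complementably in $Z(H_y)$ and that $xRy$ fails. Choose $N\in \nn$ so large that $\theta=N^{-1/2}$ satisfies
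\begin{equation}\label{choice}
80C\theta^\gamma\leqslant 1\qquad\text{and}\qquad 3/N<(2C)^{-1/\gamma}\theta.
\end{equation}
For $k\in \nn$, let $\nu_k=(N,x|_k,(0,\ldots,0))$. These sites form a chain, and they belong to $\Sigma_x$ by Theorem \ref{normal form}$(iii)$. Let $H=\hh(\{\nu_k:k\in \nn\})$ and $H'=H_y$, and let $V'$ be the vertex set of $H'$. All weights of $H$ are equal to $\theta$, and $Z(H)$ embeds $C$-complementably in $Z(H')$. Let $\delta$, $V_0$, and $(P_v)$ be given by Theorem \ref{rigidity}. We will construct an edge of $H$ for which Theorem \ref{rigidity}$(ii)$ fails.

Apply Lemma \ref{block} successively to $\nu_1,\nu_2,\ldots$, with $\ee=\delta/2$ and with $O$ equal to the union of the sets obtained at the earlier steps. For each $k$ we get a block $b_k=\{v_{k,t}:t\leqslant n(\nu_k)\}\subset V_0$ and finite sets $\Gamma_{k,t}\subset V'$. All of the sets $\Gamma_{k,t}$ are pairwise disjoint. Put
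\[ Q_k=\frac{1}{n(\nu_k)}\sum_{t=1}^{n(\nu_k)}P_{v_{k,t}}. \]

Call a site in $\Sigma_y$ \emph{correct} if its label is an initial segment of $x$. For a correct site $\nu'$, let $F(\nu')$ be the set of all sites $\nu''\preceq \nu'$. Every member of the closure of the family $\{F(\nu'):\nu'\text{ is correct}\}$ is a chain of correct sites. An infinite such chain would give $\beta\in \nn_0^\nn$ with $(x|_k,y|_k,\beta|_k)\in S$ for all $k$, and so $xRy$. Hence this family is precompact.

Let $I_k$ be the set of those sites with label $x|_k$ which are sites of vertices in $\bigcup_t\Gamma_{k,t}$. The sets $I_k$ are finite and pairwise disjoint. Let $D_k$ be the set of all vertices in $V'$ whose site $\nu'$ is correct and satisfies $F(\nu')\cap I_k\neq \varnothing$. By Lemma \ref{ptak}, we can recursively choose probability measures $\lambda_1,\ldots,\lambda_N$ on $\{k\in \nn:k\geqslant N\}$ with successive finite supports $L_1<\ldots<L_N$, so that
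\[ \lambda_i(\{k:v'\in D_k\})\leqslant \frac{\delta}{2N}\qquad\text{for all } v'\in V'\text{ and } i\leqslant N, \]
and so that
\begin{equation}\label{widths}
\text{if } i<j \text{ and } k\in L_i, \text{ then the site of each vertex in } \textstyle\bigcup_t\Gamma_{k,t} \text{ has width at most } \min L_j.
\end{equation}
Choose $(k_1,\ldots,k_N)$ at random according to $\lambda_1\times\ldots\times\lambda_N$. For $i<j$, integrating first in $k_i$ shows that the expectation of $Q_{k_j}(D_{k_i})$ is at most $\delta/(2N)$. We may therefore fix $k_j\in L_j$, $j\leqslant N$, with
\[ \frac1N\sum_{j=1}^N\sum_{i<j}Q_{k_j}(D_{k_i})\leqslant \frac{\delta}{2}. \]

The set $E=b_{k_1}\cup\ldots\cup b_{k_N}$ is an edge of $H$ contained in $V_0$. For $v=v_{k_j,t}\in E$, define
\[ w_v=\frac{1}{N\,n(\nu_{k_j})},\qquad \Gamma_v=\Gamma_{k_j,t}\setminus \bigcup_{i<j}D_{k_i}. \]
Then $w$ is a probability measure on $E$, the sets $\Gamma_v$ are pairwise disjoint, and
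\[ \sum_{v\in E}w_vP_v(V'\setminus \Gamma_v)\leqslant \delta/2+\delta/2=\delta. \]

Let $E'$ be any edge of $H'$, let $N'$ be its width, and put $T_j=\{v\in b_{k_j}:\Gamma_v\cap E'\neq \varnothing\}$. Each $j$ with $T_j\neq \varnothing$ falls under one of three cases.

\smallskip
\noindent\emph{Case 1: $N'>k_j$.} This happens for at most one $j$. Indeed, if $i<j$ and $T_i\neq \varnothing$, then $N'\leqslant k_j$ by \eqref{widths}.

\smallskip
\noindent\emph{Case 2: for some $v\in b_{k_j}$, the set $\Gamma_v\cap E'$ contains a vertex whose site has label $x|_{k_j}$.} This also happens for at most one $j$. Suppose that it happens for $i<j$, with sites $\nu'\in I_{k_i}$ and $\nu''\in I_{k_j}$. The sites occurring in $E'$ are comparable, so $\nu'\prec \nu''$. Then the vertex with site $\nu''$ belongs to $D_{k_i}$, which is impossible by the definition of $\Gamma_v$.

\smallskip
\noindent\emph{Case 3: neither of the above holds.} Then $E'$ is a union of at most $k_j$ blocks. If one of these blocks meets $\Gamma_v$ for some $v\in b_{k_j}$, then its site has a label different from $x|_{k_j}$. By Lemma \ref{block}$(ii)$ and Lemma \ref{graphs}, the block meets $\Gamma_v$ for at most $n(\nu_{k_j})/\iota(x|_{k_j})^2\leqslant n(\nu_{k_j})/k_j^2$ vertices $v\in b_{k_j}$. Hence $|T_j|\leqslant n(\nu_{k_j})/k_j\leqslant n(\nu_{k_j})/N$, that is, $w(T_j)\leqslant 1/N^2$.

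\smallskip
Since $w(T_j)\leqslant 1/N$ for every $j$, we conclude that
\[ w\bigl(\{v\in E:\Gamma_v\cap E'\neq \varnothing\}\bigr)\leqslant \frac2N+N\cdot\frac{1}{N^2}=\frac3N. \]
As $E'$ was arbitrary, this and \eqref{choice} contradict Theorem \ref{rigidity}$(ii)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $(f_n)$ be an enumeration of the functions $(f_a)$ which Section 3 associates with $\hh$, transferred to $[0,1]$ by an isomorphism of measure spaces. They depend neither on $p$ nor on $R$. Part $(i)$ follows from Proposition \ref{complemented} when $p>2$, is trivial when $p=2$, and follows by taking adjoints when $p<2$.

Let $M_x\subset \nn$ correspond to the index set of the basis of $Z(H_x)$. Whether a given $n$ belongs to $M_x$ depends on finitely many coordinates of $x$, so $x\mapsto M_x$ is continuous. Suppose first that $p>2$. Then $Y_x\cong Z(H_x)$ by Proposition \ref{complemented}, and Propositions \ref{easy} and \ref{hard} give (a) and (c). If $Y_x\cong Y_y$, then $xRy$ and $yRx$ by (a). Conversely, if $xRy$ and $yRx$, then each of $H_x$ and $H_y$ embeds into the other, and $Y_x\cong Y_y$ by Lemma \ref{CB}.

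If $p<2$ and $q$ is the conjugate exponent, then by $(i)$ the space $Y_x\subset L_p$ is isomorphic to the dual of the space $Y_x\subset L_q$. These spaces are reflexive, so (a), (b), and (c) pass to the duals.
\end{proof}

\section{Descriptive set theoretic results and operator ideals}

Throughout this section, $1<p<\infty$ and $p\neq 2$.

\subsection{Number and complexity}

\begin{corollary}\label{continuum}
There are exactly $2^{\aleph_0}$ isomorphism classes of complemented subspaces of $L_p$, and exactly $2^{\aleph_0}$ isomorphism classes of separable $\mathcal{L}_p$ spaces. In fact, there is a continuum of complemented subspaces of $L_p$ with unconditional bases, none of which is isomorphic to a complemented subspace of another.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $R$ equal to equality. The basis $(f_n)_{n\in M_x}$ is unconditional by part $(i)$ of that theorem. A complemented subspace of $L_p$ which is not isomorphic to a Hilbert space is an $\mathcal{L}_p$ space \cite{LRo}. Finally, there are only $2^{\aleph_0}$ separable Banach spaces up to isomorphism.
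\end{proof}

Let $\mathbf{SB}$ be the standard Borel space of separable Banach spaces, on which isomorphism is an analytic relation \cite{Bos}. An analytic equivalence relation is \emph{complete} if every analytic equivalence relation on a standard Borel space is the preimage of it under a Borel map. Completeness of a quasi-order is defined in the same way.

\begin{corollary}\label{complete}
On the subspaces $[f_n:n\in M]$ of $L_p$, $M\subset \nn$, isomorphism is a complete analytic equivalence relation and complemented embeddability is a complete analytic quasi-order. In particular, there is a Borel map which assigns to each $X\in \mathbf{SB}$ a complemented subspace $\Phi(X)$ of $L_p$ in such a way that $X\cong X'$ if and only if $\Phi(X)\cong \Phi(X')$.
\end{corollary}

\begin{proof}
The map $M\mapsto [f_n:n\in M]$ is Borel, since the set of those $M$ for which this span meets a given open set is open. Both relations are analytic on $\mathbf{SB}$, as each asserts the existence of operators. Given an analytic quasi-order on a standard Borel space, transfer it to $2^\nn$ by a Borel injection and add the diagonal. This produces an analytic quasi-order $R$, which is an equivalence relation if the original one was. Now apply Theorem \ref{main}.
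\end{proof}

\subsection{Ideals generated by projections}

Fix $R$ and the spaces $Y_x$ of Theorem \ref{main}. Let $\Pi_x$ be the orthogonal projection of $L_p$ onto $Y_x$, and let $\mathfrak{I}_x$ be the closed two-sided ideal of $\mathfrak{L}(L_p)$ generated by $\Pi_x$.

\begin{corollary}\label{ideals}
We have $\mathfrak{I}_x\subset \mathfrak{I}_y$ if and only if $xRy$. In particular, $\mathfrak{L}(L_p)$ has a continuum of pairwise incomparable closed ideals, each generated by a single projection.
\end{corollary}

\begin{proof}
Since $Y_y\cong Y_y\oplus Y_y$, the operators on $L_p$ which factor through $Y_y$ form an ideal, and $\mathfrak{I}_y$ is its closure. If $xRy$, then $\Pi_x$ factors through $Y_y$. Conversely, suppose that $\Pi_x\in \mathfrak{I}_y$. Then some operator on $Y_x$ which factors through $Y_y$ is at distance less than $1$ from the identity, and so is invertible. Hence $Y_x\cemb Y_y$ and $xRy$.
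\end{proof}

\subsection{Ordinal indices}

For a normalized basis $(e_i)$ and an operator $A:X\to Y$, the index $\mathbf{NP}_{(e_i)}(A,X,Y)$ of \cite{BCFW} is defined as follows. For each $K\geqslant 1$, take the order of the tree of finite sequences in the unit ball of $X$ which are $1$-dominated by $(e_i)$ and whose images $K$-dominate $(e_i)$, and then take the supremum over $K$. For $A=I_X$ this is the Bourgain index of $X$. It does not decrease when $X$ is replaced by a space into which $X$ embeds.

\begin{proposition}\label{indices}
Let $p>2$. Each of the spaces $Y_x$ constructed in Section 5 embeds into $\ell_p(\ell_2)$ and contains a copy of $\ell_p(\ell_2)$. Consequently, for every normalized basis $(e_i)$, the index $\mathbf{NP}_{(e_i)}(I_{Y_x},Y_x,Y_x)$ is independent of $x$ and of $R$.
\end{proposition}

\begin{proof}
Each of the four norms which define $Z(H_x)$ is the norm of a subspace of $\ell_p(\ell_2)$. Hence $Z(H_x)$ embeds into the sum of four copies of $\ell_p(\ell_2)$, which is isomorphic to $\ell_p(\ell_2)$.

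For the converse, choose edges $E_i$ of $H_x$ of distinct widths whose weights $\theta_i$ satisfy $\sum_i\theta_i\leqslant 1$, and choose $v_i\in E_i$. Partition $\nn$ into sets $J_{i,l}$, $l\in \nn$, of a common finite size $d_i\geqslant 1/\theta_i$, and let $g_{i,l}=\sum_{j\in J_{i,l}}e_{v_i,(E_i,j)}$. For $z=\sum_{i,l}c_{i,l}g_{i,l}$ we have
\[ \|z\|_{\col}^p=\sum_i\theta_i(d_i\theta_i)^{p/2}\Bigl(\sum_l|c_{i,l}|^2\Bigr)^{p/2}. \]
Also $\|z\|_{\row}\leqslant \|z\|_{\pt}\leqslant \|z\|_{\col}$, because the support of $z$ meets each row at most once and $d_i\theta_i\geqslant 1$. By H\"older's inequality, $\|z\|_2\leqslant \|z\|_{\col}$. Thus the vectors $g_{i,l}$ span a copy of $\ell_p(\ell_2)$.
\end{proof}

\section{Open questions and discussion}

\subsection{Smaller spaces}

For $p>2$, all of our examples are complemented in $X_p\otimes X_p$. The proof depends on the two independent families $(\xi_v)$ and $(\eta_r)$, and it does not apply to the spaces of Bourgain, Rosenthal, and Schechtman, in which $X_p\otimes X_p$ does not embed complementably \cite{A}.

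\begin{question}
Is there $\alpha<\omega_1$ for which $R^p_\alpha$ has a continuum of pairwise non-isomorphic complemented subspaces?
\end{question}

The proof also depends on the boundedness of Rosenthal's projection, so it says nothing about $L_1$ or $C[0,1]$.

\subsection{Nonlinear classification}

Heinrich and Mankiewicz showed that if two separable reflexive spaces are Lipschitz isomorphic, then each embeds complementably in the other \cite{HM}. By Theorem \ref{main}, the spaces $Y_x$ and $Y_y$ are therefore Lipschitz isomorphic only if they are isomorphic, and the Lipschitz classification of the complemented subspaces of $L_p$ is also complete analytic. Our argument distinguishes the spaces by their infinite dimensional structure alone, which leaves the uniform classification undecided.

\begin{question}
Can two of the spaces $Y_x$ be uniformly homeomorphic without being isomorphic?
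\end{question}

\end{document}
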